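# Universality of intersections of two Schubert cells

Claude

*Autonomous unpublished manuscript*

## §1. Introduction and results

In this paper we show that every finite connected complex occurs, up to homotopy, as a connected component of an intersection of two Schubert cells in a space of complete real flags.

We first recall the problem. Each complete flag in an $N$-dimensional space defines a decomposition of the flag variety $Fl_N$ into Schubert cells. Given two reference flags, pick one cell from each decomposition and intersect them. The topological study of these *pairwise intersections* was undertaken by B. Shapiro, M. Shapiro and A. Vainshtein in [SSV3].

There are good reasons to expect the case of two cells to be tractable. Intersections of many Schubert cells include realization spaces of matroids, which are arbitrarily complicated by Mnëv's theorem [Mn]; see also [BV]. A pairwise intersection, in contrast, always decomposes into products of algebraic tori and affine spaces [De, Cu, SSV3, Ha].

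Most of what is known about the real points concerns the case in which one of the cells is open. For two opposite open cells, [SSV1, SSV2] identify the components with the orbits of a group of transvections over $\mathbb F_2$, and show that there are $3\cdot2^{N-1}$ of them for $N\ge6$. This method was extended in [SSVZ, Ze, Se]. Alves and Saldanha [AS] began the study of homotopy types. They proved that if one cell is open, then all components are contractible for $N\le5$, and they found a component homotopy equivalent to a circle for $N=6$; see also [AL].

We determine which homotopy types occur among all pairwise intersections. Flags $F,F'$ are opposite if $F_i\cap F'_{N-i}=0$ for all $i$. We call them *almost opposite* if this equality never fails for two consecutive values of $i$.

**Main Theorem.** *For every finite connected simplicial complex $K$ there exist $N$ and two Schubert cells in $Fl_N$, with almost opposite reference flags, whose intersection $X$ has the following properties.*

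(i) *Some connected component of $X(\mathbb R)$ is homotopy equivalent to $K$.*

(ii) *The space $X(\mathbb C)$ is connected and has $K$ as a homotopy retract. Moreover, $\pi_1(X(\mathbb C))\cong\pi_1(K)\times\mathbb Z^d$ for some $d$.*

Every component of a real algebraic variety has the homotopy type of a finite complex, so (i) gives the complete list. In particular, every finitely presented group is the fundamental group of such a component.

In (ii) one cannot replace "almost opposite" by "opposite". For opposite flags a nonempty intersection is smooth and contains a dense torus, so its complex points have abelian fundamental group.

The Main Theorem follows from an isomorphism of schemes over $\mathbb Z$ (Theorem 2.2), which has two more consequences.

- Every Stanley–Reisner singularity occurs on a pairwise intersection (Theorem 2.4).
- Deciding whether two Schubert cells meet is NP-complete, and counting the components of their intersection is #P-hard (Theorem 2.5).

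As in Mnëv's theorem, the proof assembles a system of equations from a few elementary pieces. Here the pieces are two steps of Gaussian elimination in $4\times4$ matrices. One duplicates a variable, and the other multiplies two variables.

Precise statements are collected in §2. In §3 we replace flags by unipotent matrices. The elimination steps are analyzed in §4 and assembled in §5. In §6 we study the resulting schemes and deduce the results above. Remarks and an open problem are given in §7.

## §2. Pairwise intersections and model schemes. Main statements

### 2.1. Pairwise intersections and minors

All rings are commutative, all schemes are over $\mathbb Z$, and intersections are scheme-theoretic. Schemes $X$ and $Y$ are *stably isomorphic* if $X\times\mathbb A^a\cong Y\times\mathbb A^b$ for some $a,b$. Their real points are then homotopy equivalent, and so are their complex points.

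Let $B,B^-\subset GL_N$ be the upper and lower triangular subgroups, with unipotent radicals $U,U^-$. Thus $Fl_N=GL_N/B$. We identify permutations with permutation matrices and write $w_0$ for the longest one. Every pairwise intersection is a translate of one of the schemes
$$X(u,v,w)=BuB/B\ \cap\ wBvB/B,\qquad u,v,w\in S_N .$$
The reference flags of $X(u,v,w)$ are $B$ and $wB$.

Call $S\subset\{1,\dots,N-1\}$ *sparse* if it has no two consecutive elements. For such $S$, let $\pi_S$ be the product of the transpositions $(i,i+1)$, $i\in S$. Write $\Delta_i(g)$ for the minor of $g$ in the first $i$ rows and the first $i$ columns, and consider the conditions
$$\Delta_i(g)=0\ \text{ for } i\in S,\qquad \Delta_i(g)\ \text{ is invertible for } i\notin S. \tag{1}$$
For $\sigma,\tau\in S_N$, let $Z(\sigma,\tau,S)$ be the scheme of those $n\in U$ for which $g=\sigma n\tau$ satisfies (1). For instance, the space studied in [SSV1, SSV2] is the set of real points of $Z(1,w_0,\varnothing)$.

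**Theorem 2.1.** *The scheme $Z(\sigma,\tau,S)$ is stably isomorphic to $X(\tau^{-1},w_0\sigma,\pi_Sw_0)$. The reference flags of this intersection are almost opposite.*

### 2.2. The model schemes

Let $\Sigma\subset\mathbb A^4$ be the surface given in coordinates $(x,\bar x,y,z)$ by
$$\bar x=1-xz,\qquad x=1-\bar xy .$$
Up to signs, it is the cluster variety of type $A_2$ [FZ]. It contains two disjoint affine lines
$$D=\{x=0\}=\{(0,1,1,z)\},\qquad \bar D=\{\bar x=0\}=\{(1,0,y,1)\}.$$

Let $\mathcal I$ be a family of nonempty subsets covering $[m]=\{1,\dots,m\}$, and let $\mathcal J$ be a partition of $[m]$. The *model scheme* $V(\mathcal I,\mathcal J)\subset\Sigma^m$ is defined by
$$\prod_{i\in I}x_i=0\quad(I\in\mathcal I),\qquad \prod_{i\in J}\bar x_i=0\quad(J\in\mathcal J).$$
Put $\ell=\sum_{I\in\mathcal I}|I|$.

**Theorem 2.2.** *Let $N=2m+2\ell$ and $d=2m+3\ell-|\mathcal I|-|\mathcal J|$. There exist $\sigma,\tau\in S_N$ and a sparse set $S$ such that $Z(\sigma,\tau,S)$ is stably isomorphic to $V(\mathcal I,\mathcal J)\times\mathbb G_m^d$. They can be computed from $\mathcal I$ and $\mathcal J$ in polynomial time.*

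We regard a simplicial complex $K$ as a family of subsets of $[m]$ closed under taking subsets, and write $|K|$ for its realization. Not every element of $[m]$ has to be a vertex, so by increasing $m$ we may assume that $[m]\notin K$. Put
$$V_K=V(\mathcal I,\{[m]\}),\qquad \mathcal I=\{I\subset[m]: I\notin K\}.$$

**Theorem 2.3.** (i) *The space $V_K(\mathbb R)$ is homotopy equivalent to the disjoint union of the links of all faces of $K$. This includes the empty face, whose link is $K$.*

(ii) *The space $V_K(\mathbb C)$ retracts onto a copy of $|K|$. If $K$ is connected, then so is $V_K(\mathbb C)$, and the retraction induces an isomorphism of fundamental groups.*

The Main Theorem follows at once from Theorems 2.1–2.3.

For a simplicial complex $L$ on $[r]$, let $\mathbb Z[L]$ be its Stanley–Reisner ring. This is the quotient of $\mathbb Z[x_1,\dots,x_r]$ by the monomials $\prod_{i\in I}x_i$, $I\notin L$. Following [Va], we consider singularities up to smooth morphisms.

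**Theorem 2.4.** *For every $L$ there is a pairwise intersection, with almost opposite reference flags, on which all singularities of $\operatorname{Spec}\mathbb Z[L]$ occur.*

**Theorem 2.5.** (i) *Over any fixed field, deciding whether $X(u,v,w)$ has a point, given $N$ and $u,v,w\in S_N$, is NP-complete. Equivalently, it is NP-complete to decide whether $BuB\subset BwB\cdot BvB$.*

(ii) *Counting the connected components of $X(u,v,w)(\mathbb R)$, or of $X(u,v,w)(\mathbb C)$, is #P-hard.*

## §3. From flags to unipotent matrices

This section contains the proof of Theorem 2.1. Write $\pi=\pi_S$, so that $\pi^2=1$.

**Lemma 3.1.** *Let $R$ be a ring. A matrix $g\in GL_N(R)$ satisfies* (1) *if and only if $g\in B^-(R)\,\pi B(R)$.*

*Proof.* The matrix $\pi$ satisfies (1). Multiplication by $B^-$ on the left and by $B$ on the right changes each $\Delta_i$ by a unit. This proves one implication.

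Conversely, let $g$ satisfy (1). Block Gaussian elimination, using the invertible minors, reduces $g$ to a block diagonal matrix. It has an invertible $2\times2$ block in positions $i,i+1$ for each $i\in S$, and its other blocks are of size 1. The upper left entry of such a $2\times2$ block is $\Delta_i/\Delta_{i-1}=0$, where $\Delta_0=1$. It remains to note that
$$\begin{pmatrix}0&a\\ b&t\end{pmatrix}=\begin{pmatrix}0&1\\ 1&0\end{pmatrix}\begin{pmatrix}b&t\\ 0&a\end{pmatrix}.\qquad\square$$

*Proof of Theorem 2.1.* By the standard parametrization of Bruhat cells, the three maps
$$U\to B\tau^{-1}B/B,\qquad U^-\to B^-\sigma B/B,\qquad B^-\times U\to B^-\pi B$$
are trivial bundles whose fibers are affine spaces. Let $T$ be the scheme of pairs $(p,l)\in U\times U^-$ with $p\tau^{-1}B=\pi l\sigma B$. The first two bundles show that $T$ is the product of an affine space and
$$B\tau^{-1}B/B\ \cap\ \pi B^-\sigma B/B=X(\tau^{-1},w_0\sigma,\pi w_0).$$

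The condition defining $T$ says that $\sigma^{-1}l^{-1}\pi p\tau^{-1}=hn$, for a unique diagonal matrix $h$ and a unique $n\in U$. Equivalently,
$$\sigma n\tau=b\pi p,\qquad b=(\sigma h^{-1}\sigma^{-1})\,l^{-1}\in B^- .$$
The element $b$ determines $h$ and $l$. Hence $T$ is the scheme of all triples $(n,b,p)\in U\times B^-\times U$ with $\sigma n\tau=b\pi p$. By the third bundle and Lemma 3.1, this is the product of an affine space and $Z(\sigma,\tau,S)$.

The reference flags are $F_i=\langle e_1,\dots,e_i\rangle$ and $F'_{N-i}=\pi\langle e_{i+1},\dots,e_N\rangle$. These two subspaces meet nontrivially exactly when $i\in S$. $\square$

## §4. Gaussian elimination in generic extensions

### 4.1. Patterns and generic extensions

A *pattern* $P$ for an invertible $n\times n$ matrix $g$ over a ring $R$ consists of an ordering of its rows, an ordering of its columns, and a sparse subset of $\{1,\dots,n-1\}$. Let $R\langle g;P\rangle$ be the ring obtained from $R$ by imposing (1) on the reordered matrix. That is, we divide by the minors that must vanish and invert the others.

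Let $A$ be a square submatrix of $g$ of size $p$. After reordering, write
$$g=\begin{pmatrix}A&A_{12}\\ A_{21}&A_{22}\end{pmatrix}.$$
Once $\det A$ is inverted, the Schur complement $g/A=A_{22}-A_{21}A^{-1}A_{12}$ is defined and invertible.

Patterns $P'$ for $A$ and $P''$ for $g/A$ can be concatenated to a pattern $P'P''$ for $g$. We list the rows and columns of $A$ first, and take the sparse set $S'\cup(p+S'')$. Since $\Delta_{p+i}(g)=\det A\cdot\Delta_i(g/A)$, we have
$$R\langle g;P'P''\rangle=R[(\det A)^{-1}]\,\langle A;P'\rangle\,\langle g/A;P''\rangle. \tag{2}$$

Now let $\mathbf g=(g_1,\dots,g_k)$ be a list of invertible matrices over $R$. Its *generic extension* $E(\mathbf g)$ is the block upper triangular matrix with diagonal blocks $g_1,\dots,g_k$, whose entries above these blocks are independent indeterminates $\xi$. A pattern for $\mathbf g$ means a pattern for $E(\mathbf g)$, and we put
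$$R\langle\mathbf g;P\rangle=R[\xi]\,\langle E(\mathbf g);P\rangle .$$

We shall use three evident properties of this construction.

- The order of rows and columns inside a block is immaterial, since a pattern reorders them anyway.
- Several consecutive terms of $\mathbf g$ may be replaced by their generic extension, provided its indeterminates are adjoined to $R$.
- The construction commutes with change of the ring $R$.

For $R$-algebras we write $R_1\approx R_2$ if they become isomorphic over $R$ after finitely many polynomial variables are adjoined to each. Laurent variables are always counted explicitly.

**Lemma 4.1.** *Choose a square submatrix $A_j$ in each $g_j$; it may be empty or equal to $g_j$. Put*
$$R'=R\Big[\prod_j(\det A_j)^{-1}\Big],\qquad \mathbf g'=(A_1,\dots,A_k),\qquad \mathbf g''=(g_1/A_1,\dots,g_k/A_k).$$
*Then, for any patterns $P'$ for $\mathbf g'$ and $P''$ for $\mathbf g''$,*
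$$R\langle\mathbf g;P'P''\rangle\approx R'\langle\mathbf g';P'\rangle\langle\mathbf g'';P''\rangle .$$

*Proof.* Let $A$ be the submatrix of $E=E(\mathbf g)$ formed by the rows and columns of all the $A_j$. Then $A=E(\mathbf g')$, so $\det A=\prod\det A_j$. Divide the indeterminates into those in $A$, those in the complementary submatrix $A_{22}$, and the rest. Call these sets $\xi'$, $\xi''$ and $\eta$.

The matrices $A^{-1}$, $A_{12}$, $A_{21}$, $A_{22}$ are all block upper triangular with respect to the index $j$. Hence so is $E/A$, and its diagonal blocks are the $g_j/A_j$. Each entry above them is the corresponding element of $\xi''$ plus an element of $R'[\xi',\eta]$. We may therefore take these entries as indeterminates in place of $\xi''$. Then $E/A=E(\mathbf g'')$. The claim follows from (2), with the variables $\eta$ remaining free. $\square$

### 4.2. Multiplication

A *tile* is an invertible $2\times2$ matrix. In what follows, only the first row of a tile affects the outcome.

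**Lemma 4.2.** *Let $\mathbf Y=(Y_1,\dots,Y_k)$, $k\ge1$, be a list of tiles over $R$ with first rows $(x_i,a_i)$. There is a pattern $P_k$, depending only on $k$, such that*
$$R\langle\mathbf Y;P_k\rangle\approx R[y_1,\dots,y_k,\,e_2^{\pm1},\dots,e_k^{\pm1}]\Big[\prod_{i=1}^k(a_i+x_iy_i)^{-1}\Big]\Big/(x_1\cdots x_k).$$

*Proof.* For $k=1$ keep the given orders and take $S=\{1\}$. The left side is $R/(x_1)$. Since $Y_1$ is invertible, $a_1$ is a unit modulo $x_1$, so the right side is $(R/(x_1))[y_1]$.

Let $k\ge2$. Replace the first two tiles by their generic extension
$$\begin{pmatrix}x_1&a_1&e&f\\ b_1&t_1&p&q\\ 0&0&x_2&a_2\\ 0&0&b_2&t_2\end{pmatrix}.$$
Let $A$ be its submatrix in rows $1,2,3$ and columns $1,3,4$. Then
$$\det A=x_1(pa_2-qx_2)-b_1(ea_2-fx_2).$$

We apply Lemma 4.1 twice. First choose $A$ in the first block and the whole of every other tile. The list $\mathbf g''$ then consists of a single unit, and imposes no conditions. Next, in the list $(A,Y_3,\dots,Y_k)$, choose the entry $e$ of $A$ and the empty submatrix of every other tile. This time $\mathbf g'$ consists of a single unit. We obtain a pattern $P_k$ with
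$$R\langle\mathbf Y;P_k\rangle\approx\widetilde R\,\langle(\widetilde Y,Y_3,\dots,Y_k);P_{k-1}\rangle,\qquad \widetilde R=R[e^{\pm1},f,p,q][(\det A)^{-1}],$$
where $\widetilde Y=A/(e)$. Order the rows of $\widetilde Y$ as $3,2$ and its columns as $1,4$. Its first row is then
$$(\tilde x,\tilde a)=(-x_1x_2/e,\ a_2+x_2\eta_2),\qquad\text{where }\eta_2=-f/e .$$

Let us describe $\widetilde R$. Since $Y_2$ is invertible, we may replace $p,q$ by the variables
$$\zeta=(pa_2-qx_2)/e,\qquad \zeta'=(pt_2-qb_2)/e .$$
Then $\det A=e(x_1\zeta-b_1\tilde a)$. Regard $\tilde a$ as one more variable, subject to the relation $\tilde a=a_2+x_2\eta_2$. Since $Y_1$ is invertible, we may replace $\tilde a,\zeta$ by variables $\theta,\lambda$ defined by
$$\tilde a=x_1\theta+a_1\lambda,\qquad \zeta=b_1\theta+t_1\lambda .$$
This gives $\det A=e\lambda\det Y_1$, so inverting $\det A$ amounts to inverting $\lambda$. With $\eta_1=\theta/\lambda$ we get
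$$\widetilde R=R[e^{\pm1},\lambda^{\pm1},\zeta',\eta_1,\eta_2]\big/\big(a_2+x_2\eta_2-\lambda(a_1+x_1\eta_1)\big). \tag{3}$$

Now apply the induction hypothesis over $\widetilde R$. It adjoins variables $\tilde y,y_3,\dots,y_k$ and $k-2$ Laurent variables. It imposes $x_1\cdots x_k=0$, and it inverts $\tilde a+\tilde x\tilde y$ and the elements $a_i+x_iy_i$ for $i\ge3$. Replace $\eta_1,\eta_2$ by
$$y_1=\eta_1-\frac{x_2\tilde y}{e\lambda},\qquad y_2=\eta_2-\frac{x_1\tilde y}{e}.$$
Then $\tilde a+\tilde x\tilde y=a_2+x_2y_2$, and the relation in (3) becomes
$$a_2+x_2y_2=\lambda(a_1+x_1y_1).$$
Both $\lambda$ and the left side are units. So we may eliminate $\lambda$ and this relation, and invert $a_1+x_1y_1$ instead. The variables $\zeta'$ and $\tilde y$ are free, and $e$ is one more Laurent variable. $\square$

### 4.3. Duplication

Lemma 4.2 imposes a monomial equation, but it uses up the tiles. The next lemma imposes the same equation and leaves new tiles for later use. We write $(1)$ for the identity matrix of size 1.

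**Lemma 4.3.** *Suppose that a list $\mathbf g$ over $R$ contains $k\ge1$ disjoint triples of consecutive terms $(1),Y_i,(1)$, where $Y_i$ is a tile with first row $(x_i,a_i)$. Then there exist a ring*
$$R^\sharp=R[z_i,\varepsilon_i^{\pm1},\mu_i^{\pm1}\ (1\le i\le k),\ \dots]\big/(x_1\cdots x_k),$$
*where the dots stand for further polynomial variables and $k-1$ further Laurent variables, and tiles $Y_i^\sharp$ over $R^\sharp$ with first rows*
$$(\varepsilon_ix_i,\ \mu_ia_i+x_iz_i),$$
*with the following property. Let $\mathbf g^\sharp$ be obtained from $\mathbf g$ by replacing the $i$th triple with $Y_i^\sharp$, for every $i$. For every pattern $P^\sharp$ for $\mathbf g^\sharp$ there is a pattern $P$ for $\mathbf g$ such that*
$$R\langle\mathbf g;P\rangle\approx R^\sharp\langle\mathbf g^\sharp;P^\sharp\rangle .$$

*Proof.* Replace each triple by its generic extension. Omitting the index $i$, we write this extension as $M$ and choose in it the submatrix $A$ in rows $2,1$ and columns $2,4$:
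$$M=\begin{pmatrix}1&q&r&s\\ 0&x&a&p\\ 0&b&t&c\\ 0&0&0&1\end{pmatrix},\qquad A=\begin{pmatrix}x&p\\ q&s\end{pmatrix},\qquad \delta=\det A=xs-pq .$$
Let $Y^\sharp=M/A$, with rows ordered as $4,3$ and columns as $1,3$. Its first row is
$$-\begin{pmatrix}0&1\end{pmatrix}A^{-1}\begin{pmatrix}0&a\\ 1&r\end{pmatrix}=\delta^{-1}(-x,\ qa-rx). \tag{4}$$

Apply Lemma 4.1 to these submatrices $A$, choosing the empty submatrix in every other block. Then $\mathbf g''=\mathbf g^\sharp$, and $\mathbf g'$ is a list of $k$ tiles with first rows $(x_i,p_i)$. Take $P=P_kP^\sharp$.

By Lemma 4.2, the required relation $\approx$ holds for the following ring $R^\sharp$. For every triple, adjoin $p,q,r,s,c,y$ to $R$ and invert $\delta$ and $\nu=p+xy$. Then adjoin $k-1$ Laurent variables and divide by $x_1\cdots x_k$.

It remains to change variables. Put $s'=s+qy$, so that $\delta=xs'-q\nu$. Replacing first $p$ by $\nu$, then $s$ by $s'$, and then $q$ by $\delta$, we find
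$$R[p,q,r,s,c,y][\delta^{-1},\nu^{-1}]=R[r,s',c,y,\delta^{\pm1},\nu^{\pm1}],\qquad q=(xs'-\delta)/\nu .$$
Finally, replace $\delta,\nu,r$ by
$$\varepsilon=-\delta^{-1},\qquad \mu=-\nu^{-1},\qquad z=\delta^{-1}(s'a/\nu-r).$$
The row (4) becomes $(\varepsilon x,\ \mu a+xz)$. $\square$

## §5. Realization of the model schemes

We now assemble the lemmas of §4.

*Proof of Theorem 2.2.* Let $d_i\ge1$ be the number of members of $\mathcal I$ that contain $i$. Over $R_0=\mathbb Z[x_1,\dots,x_m]$, form a list $\mathbf g$ by writing, for $i=1,\dots,m$ in turn,
$$\underbrace{(1),\dots,(1)}_{d_i},\quad\begin{pmatrix}1&x_i\\ 0&1\end{pmatrix},\quad\underbrace{(1),\dots,(1)}_{d_i}.$$
Its generic extension is the generic element of $U\subset GL_N$, where $N=2m+2\ell$. Hence, for every pattern $P$, the ring $R_0\langle\mathbf g;P\rangle$ is the coordinate ring of some $Z(\sigma,\tau,S)$. After its columns are exchanged, the $i$th tile has first row $(x_i,1)$. We construct $P$ in two stages.

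*The equations in $x$.* Take the sets $I\in\mathcal I$ one at a time. For each of them, apply Lemma 4.3 to the tiles with numbers $i\in I$. Each application uses up one block $(1)$ on either side of each of these tiles, so the supply of such blocks is exactly sufficient.

At every step the following description holds.

- The ground ring is obtained from $R_0$ by adjoining polynomial and Laurent variables and dividing by the monomials $\prod_{i\in I}x_i$ for the sets $I$ treated so far.
- Once the $i$th tile has been used, its first row is $(\varepsilon_ix_i,\ \mu_i+x_iz_i)$. Here $\varepsilon_i,\mu_i$ are monomials in the Laurent variables, and the $z_i$ are distinct adjoined polynomial variables.

Indeed, the product of first entries killed by Lemma 4.3 is a unit times $\prod_{i\in I}x_i$. The claim about the first row is clear after the first use of a tile. A further use turns $(\varepsilon x,\ \mu+xz)$ into
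$$\big(\varepsilon'\varepsilon x,\ \mu'\mu+x(\mu'z+\varepsilon z')\big),$$
and we take $\mu'z+\varepsilon z'$ as a variable in place of the new variable $z'$.

At the end of this stage the list consists of $m$ tiles, all of which have been used. Substitute $-\mu_iz_i$ for $z_i$, and put $\bar x_i=1-x_iz_i$. After one more exchange of columns, the $i$th tile has first row
$$(\mu_i\bar x_i,\ \varepsilon_ix_i).$$

*The equations in $\bar x$.* Apply Lemma 4.1 repeatedly, with each chosen submatrix empty or a whole tile, to split the list into the sublists indexed by $J\in\mathcal J$. Apply Lemma 4.2 to each sublist. This imposes the equations $\prod_{i\in J}\bar x_i=0$. For every $i$, it also adjoins a variable $y_i$ and inverts $\varepsilon_ix_i+\mu_i\bar x_iy_i$. After rescaling $y_i$, we may take the inverted element to be
$$\kappa_i=x_i+(1-x_iz_i)y_i .$$

Regard $\kappa_i$ as a Laurent variable subject to this relation. Substitute $\kappa_ix_i$, $\kappa_iy_i$, $\kappa_i^{-1}z_i$ for $x_i$, $y_i$, $z_i$. This leaves $\bar x_i$ unchanged and multiplies the monomial equations by units. The relation becomes $1=x_i+\bar x_iy_i$, and $\kappa_i$ becomes a free Laurent variable. The remaining equations are exactly those of $V(\mathcal I,\mathcal J)$.

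All other variables are free. The number of Laurent variables is
$$\sum_{I\in\mathcal I}(3|I|-1)+\sum_{J\in\mathcal J}(|J|-1)+m=d .$$
The pattern $P$ was built by $O(N)$ explicit concatenations, so it is computable in polynomial time. $\square$

## §6. Topology of the model schemes

It remains to prove Theorems 2.3–2.5.

### 6.1. Real and complex points

The functions $x$ and $\bar x$ have no common zero on $\Sigma$. Hence $\Sigma$ is covered by two charts,
$$\{\bar x\ne0\}\cong\{(x,z):xz\ne1\},\qquad \{x\ne0\}\cong\{(\bar x,y):\bar xy\ne1\}. \tag{5}$$
Their intersection is a torus with coordinates $x,\bar x$. In particular, $\Sigma$ is smooth and irreducible. The path
$$\gamma:[0,1]\to\Sigma(\mathbb R),\qquad \gamma(t)=(t,1-t,1,1),$$
joins $D$ to $\bar D$.

For a space $W$ with disjoint subspaces $W_0,W_1$, let $\mathcal P_K(W;W_0,W_1)$ be the set of points $(p_1,\dots,p_m)\in W^m$ such that
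$$\{i:p_i\notin W_0\}\in K\qquad\text{and}\qquad p_i\in W_1\ \text{ for some } i .$$
Over $\mathbb R$ and over $\mathbb C$ we have $V_K=\mathcal P_K(\Sigma;D,\bar D)$. The space
$$Q_K=\mathcal P_K([0,1];0,1)=\{t\in[0,1]^m:\operatorname{supp}t\in K,\ \max_it_i=1\}$$
is the usual cubical subdivision of $K$ (see [BP]). The map $t\mapsto t/\sum t_i$ is a homeomorphism from $Q_K$ onto $|K|$.

**Lemma 6.1.** *Let $f:W\to W'$ be a homotopy equivalence that restricts to homotopy equivalences $W_0\to W_0'$ and $W_1\to W_1'$. Assume that the two subspaces on each side are disjoint and closed, and that the inclusion of their union is a cofibration. Then $f$ induces a homotopy equivalence*
$$\mathcal P_K(W;W_0,W_1)\to\mathcal P_K(W';W_0',W_1').$$

*Proof.* Under these assumptions $f$ is a homotopy equivalence of pairs $(W,W_0\sqcup W_1)\to(W',W_0'\sqcup W_1')$; see [Ma, Ch. 6, §5]. The homotopies of pairs start at identity maps, so they preserve each of the two subspaces. It follows that the homotopy inverse respects the two subspaces as well. Apply all these maps and homotopies coordinatewise. They preserve the conditions defining $\mathcal P_K$, because $K$ is closed under taking subsets. $\square$

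**Lemma 6.2.** (i) *The surface $\Sigma(\mathbb R)$ has two components,*
$$\Sigma_+=\{x>0\}\cup\{\bar x>0\},\qquad \Sigma_-=\{x<0,\ \bar x<0\}.$$
*Both are contractible, and both real lines $D,\bar D$ lie in $\Sigma_+$.*

(ii) *The surface $\Sigma(\mathbb C)$ is simply connected.*

*Proof.* (i) If one of $x,\bar x$ vanishes, then the other equals 1. So the disjoint open sets $\Sigma_+$ and $\Sigma_-$ cover $\Sigma(\mathbb R)$, and the lines lie in $\Sigma_+$. The set $\Sigma_-$ is a quadrant. By (5), the set $\{\bar x>0\}$ is the star-shaped domain $\{xz<1\}$, and the same holds for $\{x>0\}$ by symmetry. These two contractible open sets meet in a quadrant, so their union is contractible.

(ii) The fundamental group of the dense open torus surjects onto that of the smooth variety $\Sigma(\mathbb C)$. The loop $\{|x|=1,\ \bar x=1\}$ bounds the disc $\{(x,1,1-x,0):|x|\le1\}$. The other generator bounds a disc by symmetry. $\square$

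*Proof of Theorem 2.3.* (i) For $F\subset[m]$, consider the points of $V_K(\mathbb R)$ whose $i$th coordinate lies in $\Sigma_-$ exactly for $i\in F$. These sets are open and form a partition of $V_K(\mathbb R)$.

Neither $x$ nor $\bar x$ vanishes on $\Sigma_-$. Hence the set is empty for $F\notin K$. For $F\in K$ it equals
$$(\Sigma_-)^F\times\mathcal P_{\operatorname{lk}F}(\Sigma_+;D,\bar D),$$
where the link is regarded as a complex on $[m]\setminus F$. By Lemma 6.2(i), Lemma 6.1 applies to $\gamma:[0,1]\to\Sigma_+$. So this set is homotopy equivalent to $Q_{\operatorname{lk}F}\cong|\operatorname{lk}F|$.

(ii) The function $\rho=|x|/(|x|+|\bar x|)$ maps $\Sigma(\mathbb C)$ to $[0,1]$. It sends $D$ to $0$ and $\bar D$ to $1$, and $\rho\circ\gamma$ is the identity. Applied coordinatewise, $\gamma$ and $\rho$ exhibit $Q_K$ as a retract of $V_K(\mathbb C)$.

By Lemma 6.2(ii), the path $\gamma$ extends to a homotopy equivalence $W\to\Sigma(\mathbb C)$, where $W$ is a CW complex obtained from $[0,1]$ by attaching cells of dimension at least 2. By Lemma 6.1, $V_K(\mathbb C)$ is homotopy equivalent to the subcomplex $\mathcal P_K(W;0,1)$ of $W^m$, compatibly with the inclusions of $Q_K$. The 1-skeleton of this subcomplex lies in $Q_K$. So if $K$ is connected, then $V_K(\mathbb C)$ is connected and the map $\pi_1(Q_K)\to\pi_1(V_K(\mathbb C))$ is onto. This map is injective because $Q_K$ is a retract. $\square$

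This completes the proof of the Main Theorem. More precisely, the real locus of the intersection we have constructed is homotopy equivalent to $2^d$ disjoint copies of $\bigsqcup_{F\in K}|\operatorname{lk}F|$.

### 6.2. Singularities and complexity

*Proof of Theorem 2.4.* Regard $L$ as a complex on $[m-1]$ with $[m-1]\notin L$; enlarging the ground set does not change $\mathbb Z[L]$. Let $K$ be the cone over $L$ with apex $m$.

Consider the open subscheme of $V_K$ on which $\bar x_1,\dots,\bar x_{m-1}$ are invertible. There the equation $\bar x_1\cdots\bar x_m=0$ reads $\bar x_m=0$. Hence $x_m=z_m=1$, and $y_m$ is free. The remaining equations generate the Stanley–Reisner ideal of $L$. By (5), our subscheme is the open subset of
$$\operatorname{Spec}\mathbb Z[L][z_1,\dots,z_{m-1},y_m]$$
on which all $1-x_iz_i$, $i<m$, are invertible. Its projection to $\operatorname{Spec}\mathbb Z[L]$ is smooth. It is also surjective, as one sees by setting all $z_i=0$. Now apply Theorems 2.1 and 2.2. $\square$

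*Proof of Theorem 2.5.* The intersection $X(u,v,w)$ has a point exactly when $BuB\subset BwB\cdot BvB$. For $a\in S_N$ and a simple transposition $s$, the product $BaB\cdot BsB$ equals $BasB$ if $as>a$, and $BasB\cup BaB$ otherwise. So the inclusion is certified by a sequence of choices along a reduced word for $v$, and the problem lies in NP.

Let $\varphi$ be a Boolean formula in conjunctive normal form, with $r$ variables and no empty clause. Identify $[m]$, $m=2r$, with the set of literals. Let $\mathcal J$ consist of the pairs of opposite literals. Let $\mathcal I$ consist of these pairs together with the clauses of $\varphi$.

Consider a point of $V(\mathcal I,\mathcal J)$ over a field. Each pair contains a literal whose coordinate lies in $D$, and a literal whose coordinate lies in $\bar D$. These literals are different, since $D\cap\bar D=\varnothing$. Declare the first one true. The remaining equations say that every clause contains a true literal. Hence the points of $V(\mathcal I,\mathcal J)$ form a disjoint union of closed affine spaces, one for each satisfying assignment.

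Let $X$ be the intersection provided, in polynomial time, by Theorems 2.1 and 2.2. It has a point exactly when $\varphi$ is satisfiable. If $\varphi$ has $c$ satisfying assignments, then $X(\mathbb C)$ has $c$ components and $X(\mathbb R)$ has $2^dc$ components. Satisfiability is NP-complete and counting satisfying assignments is #P-complete, so both claims follow. $\square$

## §7. Final remarks

**7.1.** An intersection of two cells is open in the intersection of their closures. So Theorem 2.4 also holds for intersections of two Schubert varieties. Take, for example, a triangulation $L$ of $\mathbb{RP}^2$. By [Re], its Stanley–Reisner ring over a field is Cohen–Macaulay exactly when the characteristic is not 2. We obtain an intersection of two Schubert varieties whose Cohen–Macaulay property at a given point depends on the characteristic.

**7.2.** Suppose that a split semisimple group has a parabolic subgroup $P$ whose Levi factor is of type $A_{N-1}$. For $u,v,w$ in the Weyl group of this factor, both cells lie in $P/B\cong Fl_N$. Therefore our results, except for the assertion that the flags are almost opposite, hold in each of the series $B$, $C$ and $D$ as well.

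**7.3.** The two components of $\Sigma(\mathbb R)$ contain three quadrants and one quadrant respectively. They correspond to the two orbits of the transvection group of the graph $A_2$ on $\mathbb F_2^2$, a small instance of the correspondence in [SSV1, SSV2]. The orbit of length three supplies the segment from which $Q_K$ is built. The rest of the topology comes from the minors that are required to vanish. For this reason our argument does not settle the smooth case $S=\varnothing$.

**Problem.** Which homotopy types occur as components of real pairwise intersections with opposite reference flags? In particular, does every finitely presented group occur as the fundamental group of such a component?
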